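\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{examples}[definition]{Examples}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\actson}{\curvearrowright}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\Ztil}{\widetilde{Z}}
\newcommand{\Ttil}{\widetilde{T}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Perm}{\operatorname{Perm}}
\newcommand{\Stab}{\operatorname{Stab}}

\begin{document}
\begin{center}
{\LARGE\bf Superrigidity and commensurability of II$_1$ factors \vspace{2mm}\\ from finitely generated almost normal subgroups}
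\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $\Gamma$ be a countable group with a finitely generated, non-amenable, sofic, almost normal subgroup $N$ of infinite index. We prove that a cocycle for a Bernoulli action of $\Gamma$ with values in a countable group $\Lambda$ is cohomologous to a homomorphism, provided that $\Lambda$ is residually finite or that the cocycle has finite Shannon entropy on $N$. No form of property~(T) and no commuting subgroups are needed. The theorem also covers a family of generalized Bernoulli actions. We deduce orbit equivalence and W$^*$-rigidity theorems. For torsion free, residually finite hyperbolic groups of this type, we determine exactly when two of the associated II$_1$ factors admit a finite index bimodule.
\end{abstract}

\section*{Introduction}

Two II$_1$ factors are called commensurable when some non-zero bimodule between them has finite Jones index. In \cite{Va}, Vaes classified all such bimodules for a family of generalized Bernoulli crossed products $\rL^\infty(X_0^I) \rtimes \Gamma$. His proof has two halves. The first shows that a finite index bimodule preserves the Cartan subalgebras. The second uses Popa's \emph{cocycle superrigidity theorem} \cite{P1} to turn the bimodule into a commensuration of the actions. Both halves depend on an infinite almost normal subgroup of $\Gamma$ with the relative property~(T).

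Cartan subalgebras can now be located without this hypothesis. Popa and Vaes \cite{PV} did so for arbitrary actions of hyperbolic groups, and the recent preprint \cite{Car} proves uniqueness of the Cartan subalgebra for Bernoulli actions of all non-amenable groups. For Bernoulli actions, the remaining obstacle to recovering the group from the factor is therefore the cocycle problem.

Popa conjectured that the Bernoulli actions of a non-amenable group are cocycle superrigid when its first $\ell^2$-Betti number vanishes. Peterson and Sinclair \cite{PS} showed that this condition is necessary for circle valued cocycles. The classical positive results start from the relative property~(T) \cite{P1}, from a non-amenable subgroup with infinite centralizer \cite{P2}, from $\rL^2$-rigidity \cite{PS}, or from inner amenability \cite{TD} (see also \cite{Inn}). But one of the basic reasons for the first $\ell^2$-Betti number to vanish is of another kind: by L\"uck \cite{Lu} and Gaboriau \cite{Ga}, it is enough to have an \emph{infinite, finitely generated normal subgroup of infinite index.} The fundamental group of a closed hyperbolic $3$-manifold fibering over the circle has such a subgroup, although it is hyperbolic and has the Haagerup property.

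\emph{In this article,} we show that finite generation of an almost normal subgroup can replace the relative property~(T). Assuming that the subgroup is non-amenable, sofic and of infinite index, we obtain the following.
\begin{itemize}
\item All cocycles with values in a countable residually finite group untwist. So do all cocycles of finite entropy with values in an arbitrary countable group (Theorem \ref{thm.main}). The group $\Gamma$ itself need not be sofic or finitely generated.
\item The Bernoulli action is orbit equivalence superrigid and W$^*$-superrigid among the actions of residually finite groups. It is superrigid for integrable orbit equivalence among the actions of all finitely generated groups (Corollary \ref{cor.OE}).
\item For torsion free, residually finite hyperbolic groups, two of these II$_1$ factors are commensurable exactly when the actions are (Theorem \ref{thm.comm}). This extends the commensurability classification of \cite{Va}, and applies to all closed hyperbolic $3$-manifold groups.
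\end{itemize}

These results fall short of Popa's conjecture, even for the groups considered here. We do not treat cocycles of infinite entropy with values in a group that is not residually finite. Nor do we treat connected compact target groups. For that reason we decide when finite index bimodules exist, but do not compute the fusion algebra.

We keep from \cite{P1} the deformation of the Bernoulli action and the weak mixing arguments. The new step is the proof that the deformation converges uniformly on $N$. We show that a spectrally smoothed version of the deformation can be recovered from an arbitrarily sparse random sample of an $N$-orbit. By almost normality, a sparse sample of one $N$-orbit can be attached to any other $N$-orbit in the same $\Gamma$-orbit at almost no cost in entropy. If convergence were not uniform, a single process of finite entropy would then determine arbitrarily many independent ones, which soficity rules out.

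The closest earlier work is that of Kerr and Li \cite{KL}. Building on Austin \cite{Au}, they use sparse connected subsets of orbits to prove invariance of entropy under Shannon orbit equivalence, and the idea of coding a cocycle on a sparse set is taken from these papers. Bowen and Tucker-Drob \cite{BTD} use cocycle superrigidity to study entropy, whereas we argue in the opposite direction. Our entropy estimate is a quantitative variant of Kerr's theorem \cite{Ke} that sofic Bernoulli actions have completely positive entropy. Our sampling lemma is similar in spirit to robust reconstruction on trees \cite{JM}.

\section{Preliminaries and notations}

Groups are countable and probability spaces are standard. Actions on probability spaces are measure preserving and are written on the left. Null sets are ignored. Given an action $\Gamma \actson I$ on a countable set and a probability space $(X_0,\mu_0)$ that is not a single atom, the \emph{generalized Bernoulli action} on $(X,\mu) = (X_0,\mu_0)^I$ is defined by $(gx)_i = x_{g^{-1}i}$. For $I = \Gamma$, it is the plain \emph{Bernoulli action.} An infinite subgroup that acts freely on $I$ is mixing on $X$.

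A \emph{cocycle} with values in a group $\Lambda$ is a measurable map $w : \Gamma \times X \to \Lambda$ satisfying $w(gh,x) = w(g,hx) w(h,x)$. Cocycles $w_1,w_2$ are \emph{cohomologous} if $F(gx) = w_1(g,x) F(x) w_2(g,x)^{-1}$ for some measurable $F : X \to \Lambda$. We say that $w$ \emph{untwists} if it is cohomologous to a homomorphism.

A \emph{partition} is a measurable map $\alpha$ from $X$ to a countable set, and $\rH(\alpha)$ is its Shannon entropy. If $N < \Gamma$, we denote by $\sigma_N(\alpha)$ the $\sigma$-algebra generated by the maps $x \mapsto \alpha(nx)$, $n \in N$. When $N$ is generated by a finite set $S$, we say that $w$ has \emph{finite entropy on $N$} if $\rH(w(s,\cdot)) < \infty$ for all $s \in S$. This does not depend on $S$. It holds when $\Lambda$ is finitely generated and the word lengths $|w(s,\cdot)|$ are integrable, see \cite{Au}.

A subgroup $N < \Gamma$ is \emph{almost normal} if $N \cap g^{-1} N g$ has finite index in $N$ for all $g \in \Gamma$. A group $N$ is \emph{sofic} if there is a sequence of finite sets $V$ and maps $\sigma : N \to \Perm(V)$ with the following property. For all $h,k \in N$, the proportion of $v \in V$ with $\sigma_{hk} v = \sigma_h \sigma_k v$ tends to $1$, and so does the proportion with $\sigma_h v \neq \sigma_k v$ when $h \neq k$. Residually finite groups are sofic.

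A bimodule between II$_1$ factors has \emph{finite index} if its left and right dimensions are finite. Two actions are \emph{commensurable} if their restrictions to suitable finite index subgroups are conjugate, through a group isomorphism and an isomorphism of probability spaces.

The following two results are used only in the applications to II$_1$ factors.

\begin{theorem}[Special case of Theorem 1.4 in \cite{PV}] \label{thm.PV}
Let a hyperbolic group $\Lambda$ act in a trace preserving way on an amenable tracial von Neumann algebra $B$. Let $p \in B \rtimes \Lambda$ be a projection and $A \subset p(B \rtimes \Lambda)p$ an amenable von Neumann subalgebra whose normalizer generates a non-amenable algebra. Then $p\rL^2(B \rtimes \Lambda)$ contains a non-zero $A$-$B$-subbimodule of finite dimension over $B$.

In particular, the crossed product by a free ergodic action of a non-elementary hyperbolic group has a unique Cartan subalgebra up to unitary conjugacy.
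\end{theorem}

\begin{theorem}[\cite{Car}] \label{thm.Car}
The crossed product by a Bernoulli action of a non-amenable group has a unique Cartan subalgebra up to unitary conjugacy.
\end{theorem}

\section{Main results} \label{sec.main}

\begin{theorem} \label{thm.main}
Let $\Gamma \actson I$ be a fibered action with fiber $N$ (see Definition \ref{def.fibered}) and put $X = X_0^I$. Let $w : \Gamma \times X \to \Lambda$ be a cocycle with values in a countable group. If $\Lambda$ is residually finite, or if $w$ has finite entropy on $N$, then $w$ untwists.
\end{theorem}

\begin{definition} \label{def.fibered}
We say that $\Gamma \actson I$ is \emph{fibered, with fiber $N < \Gamma$,} if the following conditions hold.
\begin{itemize}
\item[(F1)] $N$ is finitely generated, non-amenable and sofic, and acts freely on $I$.
\item[(F2)] For every finite $W \subset I$ and every $m \in \N$, there are $g_1,\ldots,g_m \in \Gamma$ such that the sets $N g_i W$ are pairwise disjoint and every $N \cap g_i^{-1} N g_i$ has finite index in $N$.
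\item[(F3)] $\Gamma$ is generated by the elements $g$ for which $N \cap g^{-1} N g$ is infinite.
\end{itemize}
\end{definition}

\begin{examples} \label{ex.fibered}
The translation action $\Gamma \actson \Gamma$ is fibered in each of the following cases.
\begin{enumerate}
\item $\Gamma$ has a finitely generated, non-amenable, sofic, almost normal subgroup of infinite index.
\item $\Gamma$ is an ascending HNN extension of a finitely generated, non-amenable, sofic group.
\item $\Gamma$ is non-amenable and sofic, and has a finite index subgroup that maps onto $\Z$ with finitely generated kernel. By \cite{Ag}, this includes the fundamental groups of all closed hyperbolic $3$-manifolds. By \cite{Ki}, it includes all finitely generated, non-amenable, virtually RFRS groups with vanishing first $\ell^2$-Betti number.
\end{enumerate}
There are also examples with infinite stabilizers.
\begin{enumerate}
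\item[4.] Let $N \lhd \Gamma$ be finitely generated, non-amenable and sofic. If $L < \Gamma$ satisfies $L \cap N = \{e\}$ and $[\Gamma : LN] = \infty$, then $\Gamma \actson \Gamma / L$ is fibered.
\end{enumerate}
\end{examples}

\subsection{Orbit equivalence and W$^*$-rigidity}

\begin{corollary} \label{cor.OE}
Let $\Gamma \actson I$ be fibered with fiber $N$. Assume that $\Gamma$ has no non-trivial finite normal subgroup and acts freely on $X = X_0^I$. Put $M = \rL^\infty(X) \rtimes \Gamma$ and let $\Lambda \actson Y$ be a free ergodic action.
\begin{enumerate}
\item Suppose that the two actions are stably orbit equivalent. Suppose also that $\Lambda$ is residually finite, or that the associated cocycle can be chosen with finite entropy on $N$. Then $\Lambda \actson Y$ is induced from an action of a finite index subgroup that is conjugate to $\Gamma \actson X$. In the case of an orbit equivalence, the two actions are conjugate.
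\item Suppose that $I = \Gamma$ or that $\Gamma$ is hyperbolic. If $\Lambda$ is residually finite and $\rL^\infty(Y) \rtimes \Lambda \cong M^t$, then $\Lambda \actson Y$ is induced in the same way, from a subgroup of index $t$. In particular, $M$ has trivial fundamental group when $\Gamma$ is residually finite.
\end{enumerate}
\end{corollary}

\subsection{Existence of finite index bimodules}

\begin{theorem} \label{thm.comm}
Let $\Gamma$ and $\Lambda$ be torsion free, residually finite hyperbolic groups. Let $\Gamma \actson I$ and $\Lambda \actson J$ be fibered, with almost normal fibers, and assume that the actions on $X = X_0^I$ and $Y = Y_0^J$ are free. Then the II$_1$ factors $\rL^\infty(X) \rtimes \Gamma$ and $\rL^\infty(Y) \rtimes \Lambda$ are commensurable if and only if the actions $\Gamma \actson X$ and $\Lambda \actson Y$ are commensurable.
\end{theorem}

In the next corollary, $\rH(X_0) \in (0,\infty]$ is the Shannon entropy of the base space.

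\begin{corollary} \label{cor.explicit}
\begin{enumerate}
\item Let $\Gamma$ and $\Lambda$ be fundamental groups of closed hyperbolic $3$-manifolds. Then $\rL^\infty(X_0^\Gamma) \rtimes \Gamma$ and $\rL^\infty(Y_0^\Lambda) \rtimes \Lambda$ are commensurable if and only if there are isomorphic finite index subgroups $\Gamma_1 < \Gamma$ and $\Lambda_1 < \Lambda$ satisfying
$$[\Gamma : \Gamma_1] \, \rH(X_0) = [\Lambda : \Lambda_1] \, \rH(Y_0) \; .$$
\item Let $\Gamma = \F_n \rtimes \F_2$ be hyperbolic, with $2 \leq n < \infty$ (such groups exist by \cite{BFH}). Let $a$ be a free generator of $\F_2$ and put $I = \Gamma / \langle a \rangle$. The II$_1$ factors $\rL^\infty(X_0^I) \rtimes \Gamma$ have trivial fundamental group. Two of them are commensurable if and only if their base spaces are isomorphic.
\end{enumerate}
\end{corollary}

\subsection*{Organization of the article and the proofs}

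Section \ref{sec.entropy} contains the entropy estimate, which is the only place where soficity is used. Section \ref{sec.sampling} contains the sampling lemma. In Section \ref{sec.uniform} we combine them to show that two cocycles that are close on the generators of $N$ are close on all of $N$. The results stated above are deduced in Section \ref{sec.proofs}. Three standard lemmas on cocycles are proved in the Appendix.

\section{The entropy needed to determine independent processes} \label{sec.entropy}

In the following lemma, it is essential that the permitted error $c/4$ depends neither on $m$ nor on $L$.

\begin{lemma} \label{lem.entropy}
Let a sofic group $N$ act freely on a countable set $J$. Let $(\Omega,\mathbb{P}) = \prod_{j \in J} \Omega_j$, where the probability space $\Omega_j$ only depends on the orbit of $j$, and let $N$ act by shifts. Take $c > 0$ and measurable functions $f_1,\ldots,f_m : \Omega \to \{0,1\}$ such that
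\begin{itemize}
\item $c \leq \mathbb{P}(f_i = 1) \leq 1-c$,
\item $f_i$ only depends on the coordinates in a set $W_i \subset J$ with $|W_i| \leq L$,
\item the sets $N W_1, \ldots, N W_m$ are pairwise disjoint.
\end{itemize}
Let $\alpha$ be a partition of $\Omega$. If there are $\sigma_N(\alpha)$-measurable $f'_i : \Omega \to \{0,1\}$ with $\mathbb{P}(f_i \neq f'_i) < c/4$ for all $i$, then
$$\rH(\alpha) \geq c^2 m / L^2 \; .$$
\end{lemma}

\begin{proof}
Let $J_0 \subset J$ be a set of orbit representatives and $\Omega_0 = \prod_{j \in J_0} \Omega_j$. Writing $\omega(h) = (\omega_{h^{-1}j})_{j \in J_0}$, we identify $\Omega$ with $\Omega_0^N$. The action becomes $(n\omega)(h) = \omega(hn)$. Each $W_i$ becomes a subset of $N \times J_0$, and the projections of the $W_i$ to $J_0$ are pairwise disjoint.

Since the inequalities $\mathbb{P}(f_i \neq f'_i) < c/4$ are strict, they survive small perturbations. First replace $\alpha$ by a finite coarsening and assume that
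$$f'_i(\omega) = G_i\bigl( (\alpha(n\omega))_{n \in F} \bigr)$$
for a finite set $F \subset N$ and functions $G_i$. Next, keeping the $G_i$, approximate $\alpha$ by a partition that takes values in the same finite set and depends on finitely many of the $\omega(h)$. These changes increase $\rH(\alpha)$ by an arbitrarily small amount, so it suffices to treat this case.

Take a sofic approximation $\sigma : N \to \Perm(V)$. We write $o(1)$ for quantities that tend to zero along the approximation. Let $a(v) = (a_j(v))_{j \in J_0}$, $v \in V$, be independent random elements of $\Omega_0$, and define $\omega_v \in \Omega$ by $\omega_v(h) = a(\sigma_h v)$. Consider the random words
$$A = (\alpha(\omega_v))_{v \in V} \quad\text{and}\quad \Phi = (f_i(\omega_v))_{i \leq m, \, v \in V} \; .$$
For every possible value $b$ of $A$, define the word $G(b)$ by $G(b)_{i,v} = G_i\bigl((b_{\sigma_n v})_{n \in F}\bigr)$.

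For all but $o(1)|V|$ points $v$, the joint law of $\alpha(\omega_v)$, $f_i(\omega_v)$ and $(\alpha(\omega_{\sigma_n v}))_{n \in F}$ equals the joint law of $\alpha(\omega)$, $f_i(\omega)$ and $(\alpha(n\omega))_{n \in F}$. Denoting by $d$ the non-normalized Hamming distance, we get
\begin{align*}
\rH(A) & \leq (\rH(\alpha) + o(1)) \, |V| \; , \\
\E \, d(\Phi,G(A)) & \leq (c/4 + o(1)) \, m |V| \; , \\
\E \, d(\Phi,G(b)) & \geq (c - o(1)) \, m |V| \quad\text{uniformly in the fixed word $b$.}
\end{align*}
For fixed $b$, put $D_b = \E \, d(\Phi,G(b)) - d(\Phi,G(b))$. Evaluating this family at the random index $A$, we find that
\begin{equation} \label{eq.lower}
\E \, D_A \geq (3c/4 - o(1)) \, m |V| \; .
\end{equation}

Let $\ell_j$ be the number of pairs $(i,h)$ with $(h,j) \in W_i$. By disjointness, $\ell_j \leq L$. Also $\sum_j \ell_j \leq mL$. Changing the single variable $a_j(v)$ changes at most $\ell_j$ letters of $\Phi$. The bounded differences inequality \cite{McD}, in its exponential form, therefore gives
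$$\E \exp(\lambda D_b) \leq \exp\bigl(\lambda^2 m L^2 |V| / 8\bigr) \quad\text{for all $b$ and all}\;\; \lambda > 0 \; .$$
Write $p(b)$ for the probability that $A = b$. Pointwise, $p(A) \exp(\lambda D_A) \leq \sum_b p(b) \exp(\lambda D_b)$. Taking expectations and using Jensen's inequality, we obtain
$$\lambda \, \E \, D_A - \rH(A) \leq \lambda^2 m L^2 |V| / 8 \; .$$
The optimal $\lambda$ yields $\rH(A) \geq 2 (\E \, D_A)^2 / (m L^2 |V|)$. Together with \eqref{eq.lower}, this gives $\rH(\alpha) \geq \frac{9}{8} c^2 m / L^2$ in the limit.
\end{proof}

\section{Reconstruction from sparse samples} \label{sec.sampling}

Throughout Sections \ref{sec.sampling} and \ref{sec.uniform}, we fix a fibered action $\Gamma \actson I$ with fiber $N$ and a finite symmetric generating set $S$ of $N$. Let $\rho$ be the norm of $|S|^{-1} \sum_{s \in S} s$ in the regular representation of $N$. Since $N$ is non-amenable, $\rho < 1$. Define
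$$\chi : [-1,1] \to [0,1] : \chi(t) = \max\Bigl\{0, \frac{t-\rho}{1-\rho}\Bigr\} \; .$$

Let $(Z,\mu) = Z_0^I$ be a generalized Bernoulli action and let $w_1,w_2 : \Gamma \times Z \to \Lambda$ be two cocycles. Put
$$A_g = \{z \in Z \mid w_1(g,z) = w_2(g,z)\} \quad\text{and}\quad \alpha(z) = (w_1(s,z),w_2(s,z))_{s \in S} \; .$$
By the cocycle relation, $w_i(n,\cdot)$ is $\sigma_N(\alpha)$-measurable for all $n \in N$.

We use real Hilbert spaces. The formula
$$u(g,z) \delta_\lambda = \delta_{w_1(g,z) \lambda w_2(g,z)^{-1}}$$
defines a cocycle with values in the orthogonal group of $\ell^2(\Lambda)$. It gives a representation $\pi$ of $N$ on $\cH = \rL^2(Z,\ell^2(\Lambda))$, by $(\pi(n)\zeta)(nz) = u(n,z)\zeta(z)$. Put $T = |S|^{-1} \sum_{s \in S} \pi(s)$ and let $\xi \in \cH$ be the constant function $\delta_e$.

For $\zeta \in \cH$ and $n \in N$, define $c_n(\zeta) \in \rL^1(Z)$ by
$$c_n(\zeta)(z) = \langle u(n,z) \zeta(z) , \zeta(nz) \rangle \; .$$
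Then $c_n(\xi) = 1_{A_n}$, and the Cauchy--Schwarz inequality gives
\begin{equation} \label{eq.cont}
\|c_n(\zeta) - c_n(\zeta')\|_1 \leq (\|\zeta\| + \|\zeta'\|) \, \|\zeta - \zeta'\| \; .
\end{equation}

Finally, let $\Ztil = Z \times [0,1]^\Gamma$, with the diagonal action of $\Gamma$. We write its points as $\omega = (z,y)$ and view functions on $Z$ as functions on $\Ztil$.

\begin{lemma} \label{lem.sampling}
Let $n \in N$ and put $F = c_n(\chi(T)\xi)$. Let $g \in \Gamma$ be such that $N \cap g^{-1} N g$ has finite index in $N$. For every $\eps > 0$, there exist a finite partition $\beta$ of $\Ztil$ with $\rH(\beta) < \eps$ and a $\sigma_N(\alpha \vee \beta)$-measurable function $F'$ such that
$$\|F(g^{-1} \, \cdot \,) - F'\|_1 < \eps \; .$$
\end{lemma}

\begin{proof}
{\it The partition $\beta$.} Write $N = \bigcup_{j=1}^r a_j (N \cap g^{-1} N g)$ and put $C = \{a_1 g^{-1},\ldots,a_r g^{-1}\}$. Then
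\begin{equation} \label{eq.CN}
N g^{-1} \subset C N \; .
\end{equation}
For a finite set $\Lambda_0 \subset \Lambda$, define
$$D = \{z \in Z \mid w_i(c,c^{-1}z) \in \Lambda_0 \;\;\text{for all}\;\; c \in C, \; i = 1,2\} \; .$$
Put $\xi_D = 1_D \, \xi$ and $F_D = c_n(\chi(T) \xi_D)$. By \eqref{eq.cont}, we can fix $\Lambda_0$ so large that $\|F - F_D\|_1 < \eps$.

For $0 < p < 1$, put $D_p = \{(z,y) \in \Ztil \mid z \in D , \; y_e < p\}$. Define $\beta = (\beta_c)_{c \in C}$ by
$$\beta_c(\omega) = \begin{cases} (w_1(c,z),w_2(c,z)) & \text{if}\;\; c\omega \in D_p \; , \\ \ast & \text{otherwise.} \end{cases}$$
The partition $\beta$ takes values in a finite set that does not depend on $p$, and it equals $(\ast,\ldots,\ast)$ with probability at least $1 - |C| p$. Fix $p$ so small that $\rH(\beta) < \eps$. It remains to prove that $F' = F_D(g^{-1} \, \cdot \,)$ is $\sigma_N(\alpha \vee \beta)$-measurable.

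{\it The operator $\chi(T)$ removes the sampling error.} Perform the constructions preceding the lemma over $\Ztil$. We obtain the tensor product of $\pi$ with the Koopman representation on $\rL^2([0,1]^\Gamma)$. Denote by $\Ttil$ the corresponding averaging operator, and put $b(y) = p^{-1} 1_{[0,p)}(y_e)$.

The translates of $b-1$ under $N$ are mutually orthogonal, so they span a copy of the regular representation. By Fell's absorption principle, $\xi_D \ot (b-1)$ belongs to an invariant subspace on which $\Ttil$ has norm at most $\rho$. Since $\chi$ vanishes on $[-1,\rho]$, we get the exact equality
\begin{equation} \label{eq.exact}
\chi(T) \xi_D \ot 1 = \chi(\Ttil) (\xi_D \ot b) \; .
\end{equation}

If $q$ is a real polynomial, there is a finitely supported family of real numbers $(q_h)_{h \in N}$ such that
$$\bigl(q(\Ttil)(\xi_D \ot b)\bigr)(\omega) = \sum_{h \in N} q_h \, 1_{D_p}(h\omega) \, u(h,z)^* \delta_e \; .$$
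For $h,k \in N$, define
$$E_{h,k} = \{\omega \in \Ztil \mid h\omega \in D_p \; , \; k\omega \in D_p \; , \; hz \in A_{kh^{-1}} \} \; .$$
Because
$$\langle u(n,z) u(h,z)^* \delta_e , u(k,nz)^* \delta_e \rangle = \langle u(knh^{-1},hz) \delta_e , \delta_e \rangle \; ,$$
we have
$$c_n\bigl(q(\Ttil)(\xi_D \ot b)\bigr) = \sum_{h,k \in N} q_h \, q_k \, 1_{E_{h,kn}} \; .$$
Let $q$ tend to $\chi$ uniformly on $[-1,1]$. By \eqref{eq.cont} and \eqref{eq.exact}, the function $F_D$ is measurable with respect to the $\sigma$-algebra generated by the sets $E_{h,k}$.

{\it Moving the sample to one $N$-orbit.} It now suffices to show that $g E_{h,k} \in \sigma_N(\alpha \vee \beta)$. A point $\omega$ belongs to $g E_{h,k}$ if and only if both $hg^{-1}\omega$ and $kg^{-1}\omega$ belong to $D_p$ and
$$w_1(kg^{-1},z) \, w_1(hg^{-1},z)^{-1} = w_2(kg^{-1},z) \, w_2(hg^{-1},z)^{-1} \; .$$
Using \eqref{eq.CN}, write $hg^{-1} = c h'$ with $c \in C$ and $h' \in N$. The value $\beta_c(h'\omega)$ tells whether $hg^{-1}\omega \in D_p$. If so, it also gives $w_i(c,h'z)$, and
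$$w_i(hg^{-1},z) = w_i(c,h'z) \, w_i(h',z) \; ,$$
where the last factor is $\sigma_N(\alpha)$-measurable. The same applies to $k$, and the lemma is proved.
\end{proof}

\section{Cocycles that are close on generators are uniformly close} \label{sec.uniform}

In \cite{P1}, the conclusion of the next proposition comes from the relative property~(T). Note that the constant $\eta$ only depends on $N$ and $S$. In particular, it does not depend on the entropy of the cocycles. This is what allows us to pass from finite to residually finite target groups.

\begin{proposition} \label{prop.uniform}
Keep the notations of Section \ref{sec.sampling} and put $\eta = (1-\rho)/256$. Assume that $\Lambda$ is residually finite, or that $w_1$ and $w_2$ have finite entropy on $N$. If $\mu(A_s) \geq 1 - \eta$ for all $s \in S$, then $\mu(A_n) \geq 7/8$ for all $n \in N$.
\end{proposition}

\begin{proof}
Assume first that the cocycles have finite entropy on $N$, so that $\rH(\alpha) < \infty$. Put $\zeta = \chi(T)\xi$.

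{\it Claim.} For every $n \in N$, the function $F = c_n(\zeta)$ is constant.

Suppose that it is not. Choose a real number $a$ and $c > 0$ such that $\mu(F = a) = 0$ and $2c \leq \mu(F > a) \leq 1 - 2c$. Choose $f : Z \to \{0,1\}$, depending only on the coordinates in a finite set $W \subset I$, such that $f$ differs from $1_{\{F > a\}}$ on a set of measure less than $c/8$. Then $c \leq \mu(f = 1) \leq 1-c$.

Let $m \in \N$ and take $g_1,\ldots,g_m$ as in (F2). The function $f_i = f(g_i^{-1} \, \cdot \,)$ only depends on the coordinates in $g_i W$. Apply Lemma \ref{lem.sampling} to every $g_i$, with $\eps \leq 1/m$. We get partitions $\beta_i$ and functions $F'_i$. Since $\mu(F = a) = 0$, for $\eps$ small enough the indicator function of $\{F'_i > a\}$ differs from $f_i$ on a set of measure less than $c/4$.

The space $\Ztil$ is a product indexed by $I \sqcup \Gamma$, on which $N$ acts freely. So Lemma \ref{lem.entropy} applies and gives
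$$\rH(\alpha) + 1 \geq \rH(\alpha \vee \beta_1 \vee \cdots \vee \beta_m) \geq c^2 m / |W|^2 \; .$$
As $c$ and $W$ do not depend on $m$, this is absurd for large $m$. The claim follows.

We have $\langle T \xi,\xi \rangle = |S|^{-1} \sum_s \mu(A_s) \geq 1 - \eta$. Moreover $(1-\chi(t))^2 \leq (1-t)/(1-\rho)$ on $[-1,1]$. Hence
$$\|\xi - \zeta\|^2 \leq \frac{\eta}{1-\rho} = \frac{1}{256} \; .$$
By \eqref{eq.cont} and the claim, every $1_{A_n}$ lies at $\rL^1$-distance at most $1/8$ from a constant. Therefore
$$\min\{\mu(A_n), 1 - \mu(A_n)\} \leq 1/8 \quad\text{for all}\;\; n \in N \; .$$
On the other hand, $\mu(A_e) = 1$. Also $A_n \cap n^{-1} A_s \subset A_{sn}$, so that $\mu(A_{sn}) \geq \mu(A_n) - \eta$ for $s \in S$. Induction on the word length gives $\mu(A_n) \geq 7/8$ for all $n \in N$.

Assume now that $\Lambda$ is residually finite. Take a decreasing sequence of finite index normal subgroups $\Lambda_k$ with trivial intersection. The first part applies to the images of $w_1$ and $w_2$ in $\Lambda / \Lambda_k$. So the set where $w_1(n,z) \Lambda_k = w_2(n,z) \Lambda_k$ has measure at least $7/8$. These sets decrease to $A_n$.
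\end{proof}

\section{Proofs of the results announced in Section \ref{sec.main}} \label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $Z = (X_0 \times X_0 \times [0,1])^I$ and write its points as $(x,x',r)$. For $t \in [0,1]$, define $p_t : Z \to X$ by
$$p_t(x,x',r)_i = \begin{cases} x'_i & \text{if}\;\; r_i < t \; , \\ x_i & \text{otherwise.} \end{cases}$$
Every $p_t$ is measure preserving and $\Gamma$-equivariant. So $w^t(g,z) = w(g,p_t(z))$ is a cocycle, and it has finite entropy on $N$ if $w$ does.

A given coordinate of $p_t(z)$ and $p_{t'}(z)$ differs with probability at most $|t-t'|$. Approximate the maps $w(s,\cdot)$, $s \in S$, by maps that depend on finitely many coordinates. We then find $k \in \N$ such that, for every $0 \leq j < k$, the pair $w^{j/k}$, $w^{(j+1)/k}$ satisfies the assumptions of Proposition \ref{prop.uniform}. By that proposition and Lemma \ref{lem.close}, the restrictions of these two cocycles to $N$ are cohomologous.

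It follows that $w^0$ and $w^1$ are cohomologous on $N$. By Lemma \ref{lem.wm}, the map that implements this does not depend on $r$. By Lemma \ref{lem.untwist}, the restriction of $w$ to $N$ untwists. Replacing $w$ by a cohomologous cocycle, we may assume that $w(n,x) = \delta(n)$ for all $n \in N$.

Let $g \in \Gamma$ be such that $N_0 = N \cap g^{-1} N g$ is infinite. For $n \in N_0$, we have
$$w(g,nx) = \delta(gng^{-1}) \, w(g,x) \, \delta(n)^{-1} \; .$$
Since $N_0 \actson X$ is mixing, Lemma \ref{lem.wm} shows that $w(g,\cdot)$ is constant. The elements $g$ for which $w(g,\cdot)$ is constant form a subgroup, which equals $\Gamma$ by (F3).
\end{proof}

\begin{proof}[About Examples \ref{ex.fibered}]
Let $I = \Gamma$. The sets $NgW$ and $Ng'W$ intersect only when $g' \in NgWW^{-1}$, which is a finite union of cosets of $N$. So (F2) holds as soon as the elements $g$ with $[N : N \cap g^{-1} N g] < \infty$ meet infinitely many cosets $Ng$. This settles 1. It also settles 2, by taking the positive powers of the stable letter $t$, which satisfies $tNt^{-1} \subset N$.

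In 3, let $N$ be the kernel of $\Gamma_0 \to \Z$, where $\Gamma_0$ is the given finite index subgroup. Conditions (F1) and (F2) are clear. For $g \in \Gamma$, the group $N \cap g^{-1} N g$ contains the commutator subgroup of the non-amenable group $\Gamma_0 \cap g^{-1} \Gamma_0 g$. So it is infinite and (F3) holds.

In 4, the group $N$ acts freely on $I$, and $\Gamma$ acts transitively on the infinite set $N \backslash I$. By Neumann's lemma, any finite subset of $N \backslash I$ can be translated off any other one. This gives (F2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.OE}]
The first part is the usual argument, see \cite{P1,Fu}. A stable orbit equivalence gives a countable-to-one map $f : X \to Y$ such that $f(x') \in \Lambda f(x)$ if and only if $x' \in \Gamma x$. On every set where it is injective, $f$ multiplies the measure by one and the same constant $1/t$. The associated cocycle is given by $f(gx) = w(g,x) f(x)$.

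By Theorem \ref{thm.main}, after moving $f(x)$ within its orbit, we may assume that $f(gx) = \delta(g) f(x)$ for a homomorphism $\delta$. By freeness, the fibers of $f$ are the orbits of $\Ker \delta$. So $\Ker \delta$ has a fundamental domain in a probability space. It is therefore finite, and hence trivial.

Thus $f$ is injective and conjugates $\Gamma \actson X$ to the action of $\delta(\Gamma)$ on $f(X)$, a set of measure $1/t$. If $\lambda f(x) = f(x')$, then $x' = gx$ for some $g \in \Gamma$, and $\lambda = \delta(g)$. By ergodicity, $\Lambda \actson Y$ is induced from $\delta(\Gamma) \actson f(X)$ and $[\Lambda : \delta(\Gamma)] = t$.

In the second part, $M$ has a unique Cartan subalgebra up to unitary conjugacy, by Theorem \ref{thm.PV} or \ref{thm.Car}. So an isomorphism $\rL^\infty(Y) \rtimes \Lambda \cong M^t$ gives a stable orbit equivalence with constant $t$, and the first part applies. Finally, take $\Lambda \actson Y$ equal to $\Gamma \actson X$. Finite index subgroups of $\Gamma$ act ergodically on $X$, so that $t = 1$.
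\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.comm}]
If the actions are commensurable, the two factors have isomorphic subfactors of finite index. We prove the converse.

The assumptions pass to a finite index subgroup $\Gamma_1 < \Gamma$, with fiber $N \cap \Gamma_1$. Indeed, write $\Gamma = \Gamma_1 R$ with $R$ finite and apply (F2) to $R^{-1} W$. If $g_i = g'_i r_i$ with $g'_i \in \Gamma_1$ and $r_i \in R$, then $g'_i W \subset g_i R^{-1} W$. So Theorem \ref{thm.main} applies to all finite index subgroups of $\Gamma$ and $\Lambda$.

We use the following consequence twice. By Rokhlin's skew product theorem, an ergodic, probability measure preserving, countable-to-one extension of one of these actions is given by a cocycle into a finite permutation group. That cocycle untwists. So the extension is the product of the given action with an action on a finite set.

Write $A = \rL^\infty(X,\mu)$, $B = \rL^\infty(Y,\nu)$, $M = A \rtimes \Gamma$ and $P = B \rtimes \Lambda$. Let $\cH$ be an irreducible finite index $M$-$P$-bimodule. The commuting actions of $A$ and $B$ define a projection valued measure $E$ on $X \times Y$, which is covariant for $\Gamma \times \Lambda$.

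{\it The support of $E$.} The bimodule $\cH$ is given by an embedding of $M$ into a corner of $(\operatorname{M}_n(\mathbb{C}) \ot B) \rtimes \Lambda$. By Theorem \ref{thm.PV}, it contains a non-zero $A$-$B$-subbimodule of finite dimension over $B$. The closed span of all such subbimodules is invariant under $\Gamma$ and $\Lambda$, and hence equals $\cH$. So $E$ is concentrated on a Borel set with countable fibers over $Y$. By symmetry, the same holds over $X$.

Therefore $E$ is concentrated on a $(\Gamma \times \Lambda)$-invariant set $\Omega$ that is a countable union of graphs of partial Borel bijections. Let $m_X$ and $m_Y$ be the measures on $\Omega$ obtained by integrating the counting measures on the fibers against $\mu$ and $\nu$. After discarding a part of each graph, we may assume that $E$, $m_X$ and $m_Y$ have the same null sets. The measure $m_Y$ is invariant under $\Gamma \times \Lambda$, and it is ergodic because $\cH$ is irreducible.

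{\it An equivariant map.} The group $\Lambda$ acts freely on the countable fibers of $\Omega \to X$. So it has a Borel fundamental domain $\Omega_0 \subset \Omega$. As a right module, $\cH \cong E(\Omega_0)\cH \ot_B \rL^2(P)$. Hence
$$m_Y(\Omega_0) \leq \dim\bigl((E(\Omega_0)\cH)_B\bigr) = \dim(\cH_P) < \infty \; .$$
After normalizing the measure, $\Omega / \Lambda$ is thus an ergodic, probability measure preserving, countable-to-one extension of $\Gamma \actson X$. It is the product of $X$ with a finite set. So it has a section that is equivariant for a finite index subgroup $\Gamma_1 < \Gamma$.

Lift this section to a map $x \mapsto (x,f(x)) \in \Omega$. Then $f(gx) = w(g,x) f(x)$ for a cocycle $w : \Gamma_1 \times X \to \Lambda$. Since $\Lambda$ is residually finite, Theorem \ref{thm.main} allows us to change the lift so that
$$f(gx) = \delta(g) f(x) \quad\text{for a homomorphism}\;\; \delta : \Gamma_1 \to \Lambda \; .$$
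The map $f$ is countable-to-one and $f_* \mu \ll \nu$. The orbits of $\Ker \delta$ lie in the fibers of $f$, so $\Ker \delta$ has a fundamental domain and is finite. Since $\Gamma$ is torsion free, $\delta$ is injective.

{\it The map is a commensuration.} Put $\Lambda_1 = \delta(\Gamma_1)$. For every coset $\lambda \Lambda_1$, consider the set
$$\{(x,y) \in \Omega \mid y \in \lambda \Lambda_1 f(x)\} \; .$$
These sets are non-negligible, pairwise disjoint and $\Gamma_1$-invariant, and $\Lambda$ permutes them transitively. They give mutually orthogonal, isomorphic, non-zero left $(A \rtimes \Gamma_1)$-submodules of $\cH$. Since $\cH$ has finite dimension over $A \rtimes \Gamma_1$, the index of $\Lambda_1$ in $\Lambda$ is finite.

In particular $\Lambda_1 \actson Y$ is ergodic, so that $f_* \mu = \nu$. Now $X$ is an ergodic countable-to-one extension of $\Lambda_1 \actson Y$, and hence the product of $Y$ with a finite set. Because $\Gamma_1 \actson X$ is weakly mixing, this finite set is a point. So $f$ conjugates $\Gamma_1 \actson X$ to $\Lambda_1 \actson Y$.
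\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.explicit}]
In 1, the groups are torsion free, hyperbolic and residually finite. By \cite{Ag}, they have finite index subgroups that fiber over $\Z$ with a surface group as kernel. Passing to these subgroups does not affect commensurability, so Theorem \ref{thm.comm} applies.

The restriction of $\Gamma \actson X_0^\Gamma$ to $\Gamma_1$ is a Bernoulli action with base entropy $[\Gamma : \Gamma_1] \rH(X_0)$. For sofic groups, the base entropy is a conjugacy invariant \cite{Bo,KL0}. For groups that contain $\Z$, equal base entropies imply conjugacy \cite{St}. This proves 1.

In 2, the group $\Gamma$ is torsion free. It is residually finite, being a split extension of a finitely generated residually finite group by a residually finite group. The action $\Gamma \actson I$ is fibered by Example \ref{ex.fibered}.4. The subgroup $\langle a \rangle$ is maximal cyclic, and hence malnormal in the torsion free hyperbolic group $\Gamma$. So every $g \neq e$ fixes at most one point of $I$. It follows that $\Gamma \actson X_0^I$ is free and that $\Stab i$ has infinite orbits on $I \setminus \{i\}$.

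The fundamental group is trivial by Corollary \ref{cor.OE}. If two of the factors are commensurable, then so are the actions, by Theorem \ref{thm.comm}. Under the above condition on stabilizers, Proposition 6.10 in \cite{Va} says that every commensuration is composed of a bijection of the index sets and isomorphisms of the base spaces. In particular, the base spaces are isomorphic. The converse is obvious.
\end{proof}

\section*{Appendix A: Three lemmas on cocycles}
\renewcommand{\thesection}{A}\setcounter{definition}{0}

The following facts go back to \cite{P1}; see also \cite{Fu} and \cite{Io}. For a countable target group $\Lambda$ their proofs are short, and we include them.

\begin{lemma} \label{lem.wm}
Let $w_1,w_2 : N \times Y \to \Lambda$ be cocycles and let $N \actson U$ be weakly mixing. If a measurable map $F : Y \times U \to \Lambda$ satisfies $F(ny,nu) = w_1(n,y) F(y,u) w_2(n,y)^{-1}$, then $F$ does not depend on $u$.
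\end{lemma}
\begin{proof}
The set $\{(y,u,u') \mid F(y,u) = F(y,u')\}$ is $N$-invariant. By weak mixing, it has the form $Y_1 \times U \times U$. Since $\Lambda$ is countable, its fiber over every $y$ has positive measure. So $Y_1 = Y$.
\end{proof}

\begin{lemma} \label{lem.close}
Let $N \actson (Z,\mu)$ be ergodic and let $w_1,w_2 : N \times Z \to \Lambda$ be cocycles. If $w_1(n,\cdot) = w_2(n,\cdot)$ on a set of measure at least $7/8$ for every $n \in N$, then $w_1$ and $w_2$ are cohomologous.
\end{lemma}
\begin{proof}
Define $\pi$ and $\xi$ as in Section \ref{sec.sampling}. Let $\zeta$ be the element of minimal norm in the closed convex hull of $\pi(N)\xi$. It is invariant and satisfies $\langle \zeta,\xi \rangle \geq 7/8$. Almost every $\zeta(z)$ is a non-negative function on $\Lambda$ with sum at most $1$.

The set of $z$ for which $\zeta(z)$ takes a value larger than $1/2$ is invariant and non-negligible, so it equals $Z$. This value is taken at a unique point $F(z) \in \Lambda$. The invariance of $\zeta$ gives $F(nz) = w_1(n,z) F(z) w_2(n,z)^{-1}$.
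\end{proof}

\begin{lemma} \label{lem.untwist}
Let $N \actson X$ be weakly mixing and $w : N \times X \to \Lambda$ a cocycle. If there is a measurable map $F : X \times X \to \Lambda$ with $F(nx,ny) = w(n,x) F(x,y) w(n,y)^{-1}$, then $w$ untwists.
\end{lemma}
\begin{proof}
By Lemma \ref{lem.wm}, the product $F(x,y) F(y,x')$ does not depend on $y$. Fixing a typical $x'$, we can write $F(x,y) = a(x) b(y)$. Then
$$a(nx)^{-1} \, w(n,x) \, a(x) = b(ny) \, w(n,y) \, b(y)^{-1}$$
for almost all $(x,y)$. So both sides only depend on $n$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ag} I.~Agol, The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves and J.~Manning). {\it Doc. Math.} {\bf 18} (2013).

\bibitem{Au} T.~Austin, Behaviour of entropy under bounded and integrable orbit equivalence. {\it Geom. Funct. Anal.} {\bf 26} (2016).

\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel, Laminations, trees, and irreducible automorphisms of free groups. {\it Geom. Funct. Anal.} {\bf 7} (1997).

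\bibitem{Bo} L.~Bowen, Measure conjugacy invariants for actions of countable sofic groups. {\it J. Amer. Math. Soc.} {\bf 23} (2010).

\bibitem{BTD} L.~Bowen and R.~Tucker-Drob, Superrigidity, measure equivalence, and weak Pinsker entropy. {\it Groups Geom. Dyn.} {\bf 16} (2022).

\bibitem{Fu} A.~Furman, On Popa's cocycle superrigidity theorem. {\it Int. Math. Res. Not.} (2007).

\bibitem{Ga} D.~Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes. {\it Publ. Math. IH\'ES} {\bf 95} (2002).

\bibitem{Io} A.~Ioana, Cocycle superrigidity for profinite actions of property (T) groups. {\it Duke Math. J.} {\bf 157} (2011).

\bibitem{JM} S.~Janson and E.~Mossel, Robust reconstruction on trees is determined by the second eigenvalue. {\it Ann. Probab.} {\bf 32} (2004).

\bibitem{Ke} D.~Kerr, Bernoulli actions of sofic groups have completely positive entropy. {\it Israel J. Math.} {\bf 202} (2014).

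\bibitem{KL0} D.~Kerr and H.~Li, Bernoulli actions and infinite entropy. {\it Groups Geom. Dyn.} {\bf 5} (2011).

\bibitem{KL} D.~Kerr and H.~Li, Entropy, Shannon orbit equivalence, and sparse connectivity. {\it Math. Ann.} {\bf 380} (2021).

\bibitem{Ki} D.~Kielak, Residually finite rationally solvable groups and virtual fibring. {\it J. Amer. Math. Soc.} {\bf 33} (2020).

\bibitem{Lu} W.~L\"uck, $L^2$-Betti numbers of mapping tori and groups. {\it Topology} {\bf 33} (1994).

\bibitem{McD} C.~McDiarmid, On the method of bounded differences. In {\it Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem{PS} J.~Peterson and T.~Sinclair, On cocycle superrigidity for Gaussian actions. {\it Ergodic Theory Dynam. Systems} {\bf 32} (2012).

\bibitem{P1} S.~Popa, Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups. {\it Invent. Math.} {\bf 170} (2007).

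\bibitem{P2} S.~Popa, On the superrigidity of malleable actions with spectral gap. {\it J. Amer. Math. Soc.} {\bf 21} (2008).

\bibitem{PV} S.~Popa and S.~Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups. {\it J. Reine Angew. Math.} {\bf 694} (2014).

\bibitem{St} A.M.~Stepin, Bernoulli shifts on groups. {\it Dokl. Akad. Nauk SSSR} {\bf 223} (1975).

\bibitem{TD} R.~Tucker-Drob, Invariant means and the structure of inner amenable groups. {\it Duke Math. J.} {\bf 169} (2020).

\bibitem{Va} S.~Vaes, Explicit computations of all finite index bimodules for a family of II$_1$ factors. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008).

\bibitem{Car} {\it A proof of Popa's conjecture on Cartan subalgebras in Bernoulli crossed products.} Preprint, arXiv:2612.20870.

\bibitem{Inn} {\it W$^*$-superrigidity for Bernoulli actions of inner amenable groups.} Preprint, arXiv:2612.47384.

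\end{thebibliography}
\end{document}
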